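\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pr}{\operatorname{Prob}}
\newcommand{\act}{\curvearrowright}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\T}{\mathsf{T}}

\title[On the Galois correspondence for intermediate algebras]{On the Galois correspondence for intermediate operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

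\begin{document}

\begin{abstract}
We prove that for every probability measure preserving action $\Gamma\act(X,\nu)$ of a countable group with trivial amenable radical, all intermediate von Neumann algebras $L(\Gamma)\subseteq\cP\subseteq\Gamma\ltimes L^\infty(X,\nu)$ come from factors of the action. The same holds with any amenable tracial von Neumann algebra in place of $L^\infty(X,\nu)$, and in this form the result characterizes triviality of the amenable radical. The proof applies Powers' averaging to equivariant completely positive maps, by means of an inequality of Amrutam and Kalantar \cite{AK}. Using stationary states, we deduce the $C^*$-algebraic analogue for minimal distal actions of all $C^*$-simple groups. We also show that this analogue fails for the action of the free group on its boundary. These results settle the $C^*$-simple case of a question of Amrutam, Glasner and Glasner.
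\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Every factor $(Y,\eta)$ of a probability measure preserving (p.m.p.) action $\Gamma\act(X,\nu)$ gives a von Neumann algebra $\Gamma\ltimes L^\infty(Y,\eta)$ lying between $L(\Gamma)$ and $\Gamma\ltimes L^\infty(X,\nu)$. In the same way, the factors of a compact $\Gamma$-space $X$ give $C^*$-algebras between $C^*_r(\Gamma)$ and $\Gamma\ltimes_r C(X)$. The Galois problem for these inclusions is to decide whether there are any other intermediate algebras. Following \cite{AGG}, we call an action \emph{reflecting} if there are none.

Amrutam, Glasner and Glasner showed in \cite{AGG2} that ideals of $C^*_r(\Gamma)$ can produce intermediate algebras which are not crossed products. They asked whether factors and ideals are essentially the only sources of intermediate algebras (\cite[Question 1.1]{AGG}). They singled out the case of $C^*$-simple groups, where the question becomes whether every action is reflecting, and studied it in both the measurable and the topological settings.

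Positive answers are known under assumptions on the action. They cover non-faithful actions of a large class of $C^*$-simple groups (Amrutam \cite{Amr}), profinite and compact ergodic actions of icc groups (Jiang and Skalski \cite{JS}, Chifan and Das \cite{CD}), and rigid actions of $C^*$-simple convergence groups and lattices in $\mathrm{SL}_d(\bR)$ (\cite{AGG}). Most recently, Chifan and Flood \cite{CF} treated weakly compact actions, and free ergodic distal p.m.p.\ actions, of non-inner amenable groups. Suzuki \cite{Suz} described the intermediate algebras that already contain the crossed product of a free factor. For related results on invariant subalgebras of crossed products see \cite{ADJS,AKP}.

In this paper we solve the measurable problem for all $C^*$-simple groups, and in fact for all groups with trivial amenable radical, with no assumption on the action. Below, $\bE$ is the canonical conditional expectation onto the coefficient algebra, and $\Gamma$ acts on the crossed product by conjugation.

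\begin{theorem}\label{main}
Let $\Gamma$ be a countable group with trivial amenable radical, and let $\Gamma\act\cA$ be a trace preserving action on an amenable tracial von Neumann algebra. Then $\bE(\cP)\subseteq\cP$ for every $\Gamma$-invariant von Neumann subalgebra $\cP$ of $\Gamma\ltimes\cA$. In particular, every intermediate von Neumann algebra $L(\Gamma)\subseteq\cP\subseteq\Gamma\ltimes\cA$ is equal to $\Gamma\ltimes(\cP\cap\cA)$.
\end{theorem}

Abelian von Neumann algebras are amenable, and the invariant subalgebras of $L^\infty(X,\nu)$ correspond to the factors of the action. Hence we get the following.

\begin{cor}\label{cor:pmp}
Every p.m.p.\ action of a countable group with trivial amenable radical is reflecting.
\end{cor}

For example, for such a group $L(\Gamma)$ is a maximal von Neumann subalgebra of $\Gamma\ltimes L^\infty(X,\nu)$ exactly when the action is prime. The first assertion of Theorem \ref{main} is the commuting square condition studied in \cite{ADJS}. For our groups and algebras it excludes the case $\cP\cap\cA=\bC$, $\bE(\cP)\neq\bC$, which is left open by \cite[Theorem 1.3]{ADJS}. Thus, by \cite[Corollary 1.6]{ADJS}, for a free, prime, pointwise weakly mixing p.m.p.\ action of $\bF_n$, $n\geq2$, the only invariant subalgebras of the crossed product are $L(N)$ and $N\ltimes L^\infty(X,\nu)$ with $N$ normal.

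For an arbitrary group, the problem reduces to the amenable radical, and a non-trivial radical is always an obstruction.

\begin{theorem}\label{main-radical}
Let $\Gamma$ be a countable group with amenable radical $R$.
\begin{enumerate}
\item For every trace preserving action $\Gamma\act\cA$ on an amenable tracial von Neumann algebra, the map $\cP\mapsto\cP\cap(R\ltimes\cA)$ is a bijection from the von Neumann algebras between $L(\Gamma)$ and $\Gamma\ltimes\cA$ onto the $\Gamma$-invariant von Neumann algebras between $L(R)$ and $R\ltimes\cA$.
\item If $R\neq\{e\}$, then for some such action there is an intermediate algebra $\cP$ with $\bE(\cP)\not\subseteq\cP$.
\end{enumerate}
\end{theorem}

In the topological setting, the Galois correspondence was obtained in \cite{AGG} for uniformly rigid, and in particular equicontinuous, actions of the convergence groups and lattices mentioned above, provided the group has the approximation property. From Corollary \ref{cor:pmp} we derive it for all $C^*$-simple groups and all minimal distal actions, with no approximation property.

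\begin{theorem}\label{main-distal}
Let $\Gamma$ be a countable $C^*$-simple group, and let $\Gamma\act X$ be a minimal distal action on a compact metrizable space. Then every intermediate $C^*$-algebra $C^*_r(\Gamma)\subseteq\cB\subseteq\Gamma\ltimes_rC(X)$ is equal to $\Gamma\ltimes_rC(Y)$ for a factor $Y$ of $X$.
\end{theorem}

For general minimal actions, however, the answer to the topological question is negative, even in the presence of an invariant measure.

\begin{theorem}\label{main-examples}
For $X=\partial\bF_2$ there is a $C^*$-algebra $C^*_r(\bF_2)\subseteq\cB\subseteq\bF_2\ltimes_rC(X)$ with $\bE(\cB)\not\subseteq\cB$. The same is true for some minimal almost one-to-one extension $X$ of an isometric action of $\bF_2$.
\end{theorem}

The averaging arguments of \cite{Amr,AGG} start from an element $x$ of the intermediate algebra and take convex combinations of its conjugates. By an inequality of Amrutam and Kalantar (\cite[Lemma 2.1]{AK}), this removes $x-\bE(x)$. But it also moves $\bE(x)$, so one needs many group elements that almost fix $\bE(x)$, and a general action has none.

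We use the same inequality on a different object. Let $\bE_\cP$ be the conditional expectation onto $\cP$. The number $\tau(y\,\bE_\cP(a))$, for $a\in\cA$ and $y\in\Gamma\ltimes\cA$, does not change when $a$ and $y$ are conjugated simultaneously, so nothing is lost by averaging it. Amenability of $\cA$ bounds this pairing by a minimal tensor norm. In that norm the translates of $a$ are merely operator coefficients, which the inequality of \cite{AK} does not see. To pass from von Neumann algebras to $C^*$-algebras we then use the description of stationary states on reduced crossed products, also from \cite{AK}.\\

We end the introduction with our conventions. Groups are countable and discrete, and subalgebras contain the unit. The amenable radical of $\Gamma$ is its largest amenable normal subgroup. It is trivial if $\Gamma$ is $C^*$-simple, that is, if $C^*_r(\Gamma)$ is simple. A tracial von Neumann algebra comes with a faithful normal tracial state $\tau$, and $\|x\|_2=\tau(x^*x)^{1/2}$. We abbreviate unital completely positive to u.c.p.

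By Connes' theorem (\cite{Connes}, see also \cite{BO}), a von Neumann algebra $\cD$ is amenable if and only if there are nets of u.c.p.\ maps $\alpha_i:\cD\to M_{k_i}(\bC)$ and $\beta_i:M_{k_i}(\bC)\to\cD$ with $\beta_i(\alpha_i(a))\to a$ ultraweakly for all $a\in\cD$. Amenability is preserved by crossed products with amenable groups.

Actions on algebras are written $a\mapsto sa$. For a state $\varphi$ we put $(s\varphi)(a)=\varphi(s^{-1}a)$. Given $\mu\in\pr(\Gamma)$, the state $\varphi$ is \emph{$\mu$-stationary} if $\mu*\varphi:=\sum_s\mu(s)s\varphi$ equals $\varphi$, and $\mu$ is \emph{generating} if its support generates $\Gamma$. An action on a compact metric space $(X,d)$ is \emph{distal} if $\inf_sd(sx,sy)>0$ whenever $x\neq y$. Factors of minimal distal actions are minimal and distal (see \cite{Aus}).

\section{Powers' averaging for completely positive maps}

In this section we show that an equivariant normal u.c.p.\ map from an amenable von Neumann algebra into a tracial crossed product has no Fourier coefficients outside the amenable radical.

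Let $\Gamma\act(\cA,\tau)$ be a trace preserving action, and let $H=L^2(\cA,\tau)$. The crossed product $\Gamma\ltimes\cA$ is the von Neumann algebra generated on $\ell^2(\Gamma,H)$ by the operators
\[
(\tilde\lambda_s\xi)(t)=\xi(s^{-1}t),\qquad (c\,\xi)(t)=(t^{-1}c)\,\xi(t)\qquad(s\in\Gamma,\ c\in\cA).
\]
We have $\tilde\lambda_sc\tilde\lambda_s^*=sc$, and we keep the letter $\tau$ for the trace $\tau\circ\bE$. The subspaces $\cA\tilde\lambda_t$, $t\in\Gamma$, are mutually orthogonal and span $L^2(\Gamma\ltimes\cA)$. For a von Neumann subalgebra $\cP$, the trace preserving conditional expectation $\bE_\cP$ is the restriction of the orthogonal projection onto $L^2(\cP)$. The left regular representation on $\ell^2(\Gamma)$ is denoted by $\lambda$.

The first lemma is \cite[Lemma 2.1]{AK}, except that the coefficients are not required to be translates of one element. The proof is the same. An operator $d$ on $\ell^2(\Gamma,K)$ is \emph{diagonal} if $(d\xi)(t)=d(t)\xi(t)$ for some operators $d(t)$ on the Hilbert space $K$.

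\begin{lemma}\label{lem:dom}
Let $d_1,\dots,d_m$ be diagonal contractions on $\ell^2(\Gamma,K)$, let $t_1,\dots,t_m\in\Gamma$, and let $p_1,\dots,p_m\geq0$. Then
\[
\Big\|\sum_{j=1}^mp_jd_j\tilde\lambda_{t_j}\Big\|\leq\Big\|\sum_{j=1}^mp_j\lambda_{t_j}\Big\|.
\]
\end{lemma}

\begin{proof}
For $\xi\in\ell^2(\Gamma,K)$, the function $|\xi|:t\mapsto\|\xi(t)\|$ has the same norm as $\xi$. For every $t\in\Gamma$,
\[
\Big\|\sum_jp_j(d_j\tilde\lambda_{t_j}\xi)(t)\Big\|\leq\sum_jp_j\|\xi(t_j^{-1}t)\|=\Big(\sum_jp_j\lambda_{t_j}|\xi|\Big)(t).
\]
It remains to square this and sum over $t$.
\end{proof}

We now transfer the estimate to completely positive maps. The way amenability enters, through continuity for the minimal tensor norm, goes back to Effros and Lance \cite{EL} and Connes \cite{Connes}.

\begin{lemma}\label{lem:pairing}
Let $\cD$ be an amenable von Neumann algebra, and let $\Phi:\cD\to\Gamma\ltimes\cA$ be a normal u.c.p.\ map. For all contractions $a_j\in\cD$ and $c_j\in\cA$, all $t_j\in\Gamma$ and all $p_j\geq0$, $j=1,\dots,m$, we have
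\begin{equation}\label{eq:pairing}
\Big|\sum_{j=1}^mp_j\,\tau\big(c_j\tilde\lambda_{t_j}\Phi(a_j)\big)\Big|\leq\Big\|\sum_{j=1}^mp_j\lambda_{t_j}\Big\|.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\cD=M_k(\bC)$, and write $a^\T$ for the transpose of $a$. Define a linear functional $\omega$ on the $C^*$-algebra $M_k(\bC)\otimes(\Gamma\ltimes\cA)$ by
\[
\omega(a^\T\otimes y)=\tau(y\,\Phi(a)).
\]
For $z=\sum_ib_i^\T\otimes y_i$ we have $z^*z=\sum_{i,l}(b_lb_i^*)^\T\otimes y_i^*y_l$. So, by complete positivity of $\Phi$,
\[
\omega(z^*z)=\tau\Big(\sum_{i,l}y_l\,\Phi(b_lb_i^*)\,y_i^*\Big)\geq0 .
\]
As $\omega(1)=1$, it is a state. Hence the left side of \eqref{eq:pairing} is at most the norm of $\sum_jp_j\,a_j^\T\otimes c_j\tilde\lambda_{t_j}$. On $\ell^2(\Gamma,\bC^k\otimes H)$ the operators $a_j^\T\otimes c_j$ are diagonal contractions, and \eqref{eq:pairing} follows from Lemma \ref{lem:dom}.

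In general, take u.c.p.\ maps $\alpha_i:\cD\to M_{k_i}(\bC)$ and $\beta_i:M_{k_i}(\bC)\to\cD$ with $\beta_i\circ\alpha_i\to\mathrm{id}$ pointwise ultraweakly. The first case, applied to $\Phi\circ\beta_i$ and the contractions $\alpha_i(a_j)$, gives \eqref{eq:pairing} with $\beta_i(\alpha_i(a_j))$ in place of $a_j$. Since $\Phi$ and $\tau$ are normal, we may pass to the limit.
\end{proof}

The right side of \eqref{eq:pairing} is controlled by the following form of Powers' averaging. It is due to Haagerup (\cite[Section 4]{Haagerup}), and rests on the description of traces on $C^*_r(\Gamma)$ in \cite{BKKO}. If $R$ is the amenable radical of $\Gamma$, then
\begin{equation}\label{eq:Haagerup}
0\in\overline{\operatorname{conv}}^{\,\|\cdot\|}\{\lambda_{sts^{-1}}:s\in\Gamma\}\qquad\text{for every }t\in\Gamma\setminus R .
\end{equation}

\begin{theorem}\label{thm:ucp}
Let $\Gamma$ be a group with amenable radical $R$, let $\Gamma\act\cA$ be a trace preserving action on a tracial von Neumann algebra, and let $\Gamma\act\cD$ be an action on an amenable von Neumann algebra. Then every $\Gamma$-equivariant normal u.c.p.\ map $\Phi:\cD\to\Gamma\ltimes\cA$ takes its values in $R\ltimes\cA$.
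\end{theorem}

\begin{proof}
Fix contractions $a\in\cD$ and $c\in\cA$, and $t\in\Gamma\setminus R$. As $\tau$ is a trace and $\Phi(sa)=\tilde\lambda_s\Phi(a)\tilde\lambda_s^*$, we have
\[
\tau\big(c\tilde\lambda_t\Phi(a)\big)=\tau\big((sc)\tilde\lambda_{sts^{-1}}\Phi(sa)\big)\qquad(s\in\Gamma).
\]
Thus, for $s_1,\dots,s_m\in\Gamma$ and weights $p_j\geq0$ with sum $1$, Lemma \ref{lem:pairing} gives
\[
\big|\tau\big(c\tilde\lambda_t\Phi(a)\big)\big|=\Big|\sum_jp_j\,\tau\big((s_jc)\tilde\lambda_{s_jts_j^{-1}}\Phi(s_ja)\big)\Big|\leq\Big\|\sum_jp_j\lambda_{s_jts_j^{-1}}\Big\|.
\]
By \eqref{eq:Haagerup}, the left side is zero. So $\Phi(a)$ is orthogonal to $(\cA\tilde\lambda_t)^*=\cA\tilde\lambda_{t^{-1}}$ for every $t\notin R$, which means that $\Phi(a)\in R\ltimes\cA$.
\end{proof}

\begin{remark}
When $\cA=\bC$ and $\Phi$ is an inclusion, Theorem \ref{thm:ucp} is the theorem of Amrutam, Hartman and Oppelmayer \cite{AHO} that amenable invariant subalgebras of $L(\Gamma)$ lie in $L(R)$. Zhou \cite{Zhou} extended their theorem to crossed products. For our purpose it is essential that $\Phi$ need not be multiplicative, since we do not know in advance that $\bE_\cP(\cA)$ generates an amenable algebra.
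\end{remark}

\section{Stationary states and distal actions}

In this section we prove that, for a minimal distal action of a $C^*$-simple group, every state on the reduced crossed product can be averaged to a trace coming from an invariant measure. This is what makes Theorem \ref{main} applicable to $C^*$-subalgebras. The two lemmas below are classical in substance (see \cite{Knapp,Glasner,Fur98}), and we prove them in the form we need.

We use Furstenberg's structure theorem as follows (\cite{Fur63}, see also \cite{Aus}). Let $X$ be a minimal distal metrizable $\Gamma$-space, and let $Z$ be a factor with $C(Z)\neq C(X)$. Then there is a factor $Z'$ with $C(Z)\subsetneq C(Z')\subseteq C(X)$ which is an isometric extension of $Z$. That is, there are a compact $\Gamma$-space $\hat Z$, a free continuous right action of a compact group $K$ on $\hat Z$ commuting with $\Gamma$, and a closed subgroup $L\subsetneq K$, such that the map $Z'\to Z$ is $\hat Z/L\to\hat Z/K$.

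Let us say that a column $f=(f_1,\dots,f_r)^\T\in C(X)^r$ is \emph{isometric over $Z$} if for every $s\in\Gamma$ there is a contraction $U_s\in M_r(C(Z))$ with $sf=U_sf$.

\begin{lemma}\label{lem:column}
Let $X$ be a minimal distal metrizable $\Gamma$-space, and let $Z$ be a factor with $C(Z)\neq C(X)$. Then there is a column $f\in C(X)^r$, isometric over $Z$, whose entries do not all belong to $C(Z)$.
\end{lemma}

\begin{proof}
Take $Z'$, $\hat Z$, $K$ and $L$ as above. By the Peter--Weyl theorem there are a unitary representation $\rho$ of $K$ on a finite dimensional space $V$ and a vector $v\in V$ which is fixed by $L$ but not by $K$.

Consider the continuous maps $F:\hat Z\to V^*$ satisfying $F(xk)=F(x)\rho(k)$. Such a map can take any prescribed value at a given point $x$. Indeed, define it on the orbit $xK$ by this formula, extend it to a continuous map $G$ on $\hat Z$, and put $F(y)=\int_KG(yk)\rho(k)^{-1}\,dk$. By compactness, finitely many of these maps form the rows of a continuous map $T:\hat Z\to\operatorname{Hom}(V,\bC^r)$ with $T(xk)=T(x)\rho(k)$ and every $T(x)$ injective. Replacing $T$ with $T(T^*T)^{-1/2}$, we may assume that every $T(x)$ is an isometry.

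Put $f(x)=T(x)v$ and $U_s(x)=T(s^{-1}x)T(x)^*$. The function $f$ is $L$-invariant and not $K$-invariant, so $f\in C(Z')^r\setminus C(Z)^r$. The function $U_s$ is $K$-invariant and has norm at most one, and $U_s(x)f(x)=T(s^{-1}x)v=(sf)(x)$.
\end{proof}

\begin{lemma}\label{lem:distal}
Let $X$ be a minimal distal metrizable $\Gamma$-space.
\begin{enumerate}
\item If $\mu\in\pr(\Gamma)$ is generating, then every $\mu$-stationary $\nu\in\pr(X)$ is $\Gamma$-invariant.
\item For every factor $Y$ of $X$ there is an equivariant conditional expectation $C(X)\to C(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Zorn's lemma there is a maximal invariant $C^*$-subalgebra $C(Z)\subseteq C(X)$ on which $\nu$ is invariant. The columns that are isometric over $Z$ include the constant $1$, and are closed under complex conjugation and tensor products. So the functions $g^\T f$, with $f\in C(X)^r$ isometric over $Z$, $g\in C(Z)^r$ and $r\geq1$, span a dense subspace of an invariant $C^*$-algebra $\mathcal C\supseteq C(Z)$.

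Fix such an $f$, and define functionals $\ell_s(g)=(s\nu)(g^\T f)$ on $C(Z)^r$. Then
\[
\ell_s(g)=\nu\big((s^{-1}g)^\T U_{s^{-1}}f\big)=\ell_e\big(U_{s^{-1}}^\T(s^{-1}g)\big).
\]
Since $\nu$ is invariant on $C(Z)$, the map $g\mapsto U_{s^{-1}}^\T(s^{-1}g)$ is a contraction of $L^2(Z,\nu)^r$. Hence $\|\ell_s\|\leq\|\ell_e\|<\infty$ in the dual of this Hilbert space. Stationarity gives $\ell_e=\sum_s\mu(s)\ell_s$, so by strict convexity $\ell_s=\ell_e$ whenever $\mu(s)>0$. As $\mu$ is generating, $\nu$ is invariant on $\mathcal C$. By maximality $\mathcal C=C(Z)$, and Lemma \ref{lem:column} gives $Z=X$.

(2) By Zorn's lemma, the identity of $C(Y)$ has a maximal extension to an equivariant conditional expectation $C(Z)\to C(Y)$, with $C(Z)\subseteq C(X)$ invariant. If $Z\neq X$, take $Z'=\hat Z/L$ as above. Integration over $K$ is an equivariant conditional expectation $C(Z')\to C(Z)$, and composing with it contradicts maximality.
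\end{proof}

Following Hartman and Kalantar \cite{HartKal}, a measure $\mu\in\pr(\Gamma)$ is called \emph{$C^*$-simple} if the canonical trace is the only $\mu$-stationary state on $C^*_r(\Gamma)$. We need two facts from \cite{AK}. First, every countable $C^*$-simple group has a generating $C^*$-simple measure (\cite[Lemma 4.1]{AK}). Second, if $\mu$ is $C^*$-simple, then each $\mu$-stationary state on $\Gamma\ltimes_rC(X)$ equals $\nu\circ\bE$ for a $\mu$-stationary $\nu\in\pr(X)$ (\cite[Theorem 3.1]{AK}).

\begin{theorem}\label{thm:states}
Let $\Gamma$ be a $C^*$-simple group, and let $X$ be a minimal distal metrizable $\Gamma$-space. For every state $\varphi$ on $\Gamma\ltimes_rC(X)$ there is an invariant $\nu\in\pr(X)$ such that $\nu\circ\bE$ belongs to the weak$^*$ closed convex hull of $\{s\varphi:s\in\Gamma\}$.
\end{theorem}

\begin{proof}
Let $\mu$ be a generating $C^*$-simple measure. Any weak$^*$ cluster point of the states $\frac1n\sum_{k=1}^n\mu^{*k}*\varphi$ is $\mu$-stationary and lies in the closed convex hull of the orbit of $\varphi$. It is therefore of the form $\nu\circ\bE$ with $\nu$ stationary, and $\nu$ is invariant by Lemma \ref{lem:distal}.
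\end{proof}

\section{Proofs of the main results}

We now prove the theorems of the introduction, beginning with those on von Neumann algebras.\\

\noindent
{\it Proof of Theorems \ref{main} and \ref{main-radical}.}\
Let $R$ be the amenable radical of $\Gamma$, let $\cA$ be amenable, and write $\bE_R$ for the trace preserving conditional expectation onto $R\ltimes\cA$. The algebra $R\ltimes\cA$ is amenable and $\Gamma$-invariant. Let $\cP\subseteq\Gamma\ltimes\cA$ be a $\Gamma$-invariant von Neumann subalgebra. By uniqueness of the trace preserving expectation, $\bE_\cP$ is equivariant. Theorem \ref{thm:ucp}, applied to its restriction to $\cD=R\ltimes\cA$, gives
\[
\bE_\cP(R\ltimes\cA)\subseteq R\ltimes\cA .
\]
So the orthogonal projection onto $L^2(\cP)$ leaves $L^2(R\ltimes\cA)$ invariant, and hence commutes with the projection onto it. Thus $\bE_R\bE_\cP=\bE_\cP\bE_R$, and
\begin{equation}\label{eq:square}
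\bE_R(\cP)=\cP\cap(R\ltimes\cA).
\end{equation}

Now assume that $\cP\supseteq L(\Gamma)$, in which case invariance is automatic, and put $\cQ=\cP\cap(R\ltimes\cA)$. Let $S$ be a set of representatives for $\Gamma/R$. Every $x\in\cP$ has the $\|\cdot\|_2$-convergent expansion
\[
x=\sum_{s\in S}\bE_R(x\tilde\lambda_s^*)\,\tilde\lambda_s ,
\]
whose coefficients lie in $\cQ$ by \eqref{eq:square}. Hence $\cP$ is generated by $\cQ$ and $L(\Gamma)$. For $R=\{e\}$, this and \eqref{eq:square} prove Theorem \ref{main}. For general $R$, it shows that the map in Theorem \ref{main-radical}(1) is injective.

To see that the map is onto, let $L(R)\subseteq\cQ\subseteq R\ltimes\cA$ be $\Gamma$-invariant. The span of the sets $\cQ\tilde\lambda_s$, $s\in\Gamma$, is a $*$-algebra, which $\bE_R$ maps onto $\cQ$. Its weak closure $\cP$ contains $L(\Gamma)$, and $\cP\cap(R\ltimes\cA)=\cQ$ by normality of $\bE_R$.

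For Theorem \ref{main-radical}(2), let $N\neq\{e\}$ be any normal subgroup, and let $\Gamma$ act on $L(N)$ by conjugation. The group
\[
G=\{(s,t)\in\Gamma\times\Gamma:st^{-1}\in N\}
\]
is the semidirect product of $N\times\{e\}$ by the diagonal copy of $\Gamma$, so $L(G)=\Gamma\ltimes L(N)$. The flip $(s,t)\mapsto(t,s)$ induces an automorphism of $L(G)$, whose fixed point algebra $\cP$ contains the diagonal $L(\Gamma)$. For $r\in N\setminus\{e\}$, the element $x=\lambda_{(r,e)}+\lambda_{(e,r)}$ belongs to $\cP$, while $\bE(x)=\lambda_{(r,e)}$ does not. Taking $N=R$ completes the proof.\qed

\begin{remark}
Taking $N=\Gamma$ in the last paragraph shows that amenability of $\cA$ cannot be omitted from Theorem \ref{main}. If instead $N$ is abelian and $\Gamma$ is icc, the example is the ergodic p.m.p.\ action on the dual group of $N$. Its product with a Bernoulli shift is free, ergodic and not reflecting. This applies to $\bZ^2\rtimes\mathrm{SL}_2(\bZ)$. So for the classes of groups in \cite{CD,CF}, which allow a non-trivial amenable radical, some restriction on the action is unavoidable. We do not claim that every group with non-trivial radical has a non-reflecting action on an \emph{abelian} von Neumann algebra.
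\end{remark}

\noindent
{\it Proof of Theorem \ref{main-distal}.}\
Let $C(Y)$ be the $C^*$-algebra generated by $\bE(\cB)$, and let $C(Z)=\cB\cap C(X)$. Both are invariant, and $C(Z)\subseteq C(Y)$. We first show that they are equal. By Lemma \ref{lem:column}, applied to $Y$, it suffices to prove that if $f\in C(Y)^r$ is isometric over $Z$, then its entries belong to $\cB$.

Represent $\Gamma\ltimes_rC(X)$ in its universal representation. Let $W$ be a unitary in the commutant $\cB'$, let $\xi$ be a unit vector, and consider the state
\[
\varphi(x)=\tfrac12\langle x\xi,\xi\rangle+\tfrac12\langle xW\xi,W\xi\rangle .
\]
Fix $s\in\Gamma$. Applying $s^{-1}$ to $sf=U_sf$, we get $f=V(s^{-1}f)$, where $V=s^{-1}U_s$ is a contraction in $M_r(C(Z))$. Since $W$ commutes with $C(Z)$, we have $[W,f_i]\xi=\sum_jV_{ij}[W,s^{-1}f_j]\xi$, and so
\[
\Delta:=\sum_{i=1}^r\big\|[W,f_i]\xi\big\|^2\leq\sum_{j=1}^r\big\|[W,s^{-1}f_j]\xi\big\|^2 .
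\]
Let $b_1,\dots,b_r\in\cB$ be arbitrary, and put $h_j=f_j-b_j$. As $s^{-1}b_j\in\cB$ commutes with $W$, we have $[W,s^{-1}f_j]=[W,s^{-1}h_j]$. Therefore
\[
\Delta\leq2\sum_j\Big(\|(s^{-1}h_j)\xi\|^2+\|(s^{-1}h_j)W\xi\|^2\Big)=4\,(s\varphi)\Big(\sum_jh_j^*h_j\Big).
\]
This holds for every $s\in\Gamma$. By Theorem \ref{thm:states} there is an invariant $\nu\in\pr(X)$, depending only on $\varphi$, such that
\begin{equation}\label{eq:defect}
\Delta\leq4\sum_{j=1}^r\|f_j-b_j\|_2^2\qquad\text{for all }b_1,\dots,b_r\in\cB,
\end{equation}
where the norm is that of the trace $\nu\circ\bE$.

By minimality $\nu$ has full support, so $\Gamma\ltimes_rC(X)$ embeds in $\Gamma\ltimes L^\infty(X,\nu)$, compatibly with $\bE$. By Theorem \ref{main}, the weak closure of $\cB$ in the latter algebra contains $\bE(\cB)$, and hence $C(Y)$. So the right side of \eqref{eq:defect} can be made arbitrarily small, and $\Delta=0$. As $W$ and $\xi$ were arbitrary, $f_i\in\cB''$ for all $i$. In the universal representation, the ultraweak topology restricts to the weak topology of the Banach space $\Gamma\ltimes_rC(X)$. Hence $f_i\in\cB$ by the Hahn--Banach theorem.

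We have shown that $\Gamma\ltimes_rC(Y)\subseteq\cB$. For the other inclusion, take an equivariant conditional expectation $\theta:C(X)\to C(Y)$ from Lemma \ref{lem:distal}. Being equivariant and u.c.p., it induces a u.c.p.\ map $\Theta:\Gamma\ltimes_rC(X)\to\Gamma\ltimes_rC(Y)$ with $\Theta(g\tilde\lambda_s)=\theta(g)\tilde\lambda_s$ (see \cite[Section 4.1]{BO}). For $b\in\cB$ and $s\in\Gamma$ we have $\bE(b\tilde\lambda_s^*)\in C(Y)$, so
\[
\bE\big(\Theta(b)\tilde\lambda_s^*\big)=\theta\big(\bE(b\tilde\lambda_s^*)\big)=\bE(b\tilde\lambda_s^*).
\]
An element of the reduced crossed product is determined by its Fourier coefficients, and thus $b=\Theta(b)\in\Gamma\ltimes_rC(Y)$.\qed\\

The examples for Theorem \ref{main-examples} come from the following lemma. It uses an ideal in the group algebra of a stabilizer, in place of the ideals of $C^*_r(\Gamma)$ used in \cite{AGG2}; compare also the role of freeness in \cite{Suz}.

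\begin{lemma}\label{lem:pair}
Let $X$ be a compact $\Gamma$-space, let $a\in\Gamma\setminus\{e\}$, and let $\Lambda=\langle a\rangle$. Suppose that $x_+,x_-\in X$ are fixed by $a$, and that some $f\in C(X)$ satisfies $f(x_+)\neq f(x_-)$ and $f(sx_+)=f(sx_-)$ for all $s\notin\Lambda$. Then there is a $C^*$-algebra $C^*_r(\Gamma)\subseteq\cB\subseteq\Gamma\ltimes_rC(X)$ with $\bE(\cB)\not\subseteq\cB$.
\end{lemma}

\begin{proof}
Since $\Lambda$ is amenable and fixes $x_\pm$, the formula $g\tilde\lambda_t\mapsto g(x_\pm)$ defines a character of $\Lambda\ltimes_rC(X)$. Compose it with the canonical expectation $\Gamma\ltimes_rC(X)\to\Lambda\ltimes_rC(X)$. The GNS representations $\pi_\pm$ of the two resulting states both act on $\ell^2(\Gamma/\Lambda)$, by
\[
\pi_\pm(\tilde\lambda_t)\delta_{s\Lambda}=\delta_{ts\Lambda},\qquad\pi_\pm(g)\delta_{s\Lambda}=g(sx_\pm)\delta_{s\Lambda}.
\]
So $\cB=\{x:\pi_+(x)=\pi_-(x)\}$ is a $C^*$-algebra containing $C^*_r(\Gamma)$. By assumption, $\pi_+(f)-\pi_-(f)$ is a non-zero multiple of the projection onto $\bC\delta_\Lambda$. In particular $f\notin\cB$. But $\delta_\Lambda$ is fixed by $a$, so $(1-\tilde\lambda_a)f\in\cB$, and $\bE((1-\tilde\lambda_a)f)=f$.
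\end{proof}

\noindent
{\it Proof of Theorem \ref{main-examples}.}\
Let $\Gamma=\bF_2=\langle a,b\rangle$ and $\Lambda=\langle a\rangle$. In the space $\partial\bF_2$ of infinite reduced words, take $x_\pm=a^{\pm\infty}$, and let $f$ be the indicator function of the words whose first letter is $a$. Then $f(x_+)=1$ and $f(x_-)=0$. Any $s\notin\Lambda$ can be written as $wa^n$, with $w$ a reduced word ending in $b^{\pm1}$. Both $sx_+$ and $sx_-$ then begin with $w$, so Lemma \ref{lem:pair} applies.

For the second example, embed $\Gamma$ as a dense subgroup of $\mathrm{SO}(3)$, so that it acts minimally and isometrically on the sphere $S^2$. Let $y\in S^2$ be a fixed point of $a$. Its stabilizer is abelian and contains $a$, so it equals $\Lambda$. The function $f(z)=\sin(1/|z-y|)$ is continuous and $\Lambda$-invariant on $S^2\setminus\{y\}$. Put $Y_0=S^2\setminus\Gamma y$, and let $X$ be the spectrum of the $C^*$-subalgebra of $\ell^\infty(Y_0)$ generated by $C(S^2)$ and the translates $sf$, $s\in\Gamma$. Then $Y_0$ is a dense subset of $X$, and there is a factor map $q:X\to S^2$. Since $sf$ is continuous on $S^2\setminus\{sy\}$, we have
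\begin{equation}\label{eq:fibre}
(sf)(x)=(sf)(q(x))\qquad\text{whenever }q(x)\neq sy .
\end{equation}
So the fibres of $q$ over $Y_0$ are singletons. A non-empty closed invariant subset of $X$ maps onto $S^2$, hence contains $Y_0$ and equals $X$. Thus $X$ is a minimal almost one-to-one extension of $S^2$. As $\Gamma y$ is countable, Lebesgue measure lifts to an invariant measure on $X$.

The circles on which $f=1$, and those on which $f=-1$, meet $Y_0$ and accumulate at $y$. So there are $x_\pm\in q^{-1}(y)$ with $f(x_\pm)=\pm1$. By \eqref{eq:fibre} and the $\Lambda$-invariance of $f$, a point of $q^{-1}(y)$ is determined by the value of $f$ at it, and therefore $ax_\pm=x_\pm$. For $s\notin\Lambda$ we have $sy\neq y$, and \eqref{eq:fibre} gives $f(sx_+)=f(sy)=f(sx_-)$. Hence Lemma \ref{lem:pair} applies again.\qed

\begin{thebibliography}{99}

\bibitem{Amr} T.~Amrutam, \emph{On intermediate subalgebras of $C^*$-simple group actions}, Int. Math. Res. Not. IMRN (2021), no.~21, 16193--16204.

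\bibitem{ADJS} T.~Amrutam, A.~Dudko, Y.~Jiang and A.~Skalski, \emph{Invariant von Neumann subalgebras of crossed products and tensor products}, arXiv:2610.19023.

\bibitem{AGG} T.~Amrutam, E.~Glasner and Y.~Glasner, \emph{Crossed products of dynamical systems; rigidity vs.\ strong proximality}, arXiv:2404.09803.

\bibitem{AGG2} T.~Amrutam, E.~Glasner and Y.~Glasner, \emph{Non-abelian factors for actions of $\mathbb Z$ and other non-$C^*$-simple groups}, J. Funct. Anal. \textbf{287} (2024).

\bibitem{AHO} T.~Amrutam, Y.~Hartman and H.~Oppelmayer, \emph{On the amenable subalgebras of group von Neumann algebras}, arXiv:2309.10494.

\bibitem{AK} T.~Amrutam and M.~Kalantar, \emph{On simplicity of intermediate $C^*$-algebras}, Ergodic Theory Dynam. Systems \textbf{40} (2020), 3181--3187.

\bibitem{AKP} T.~Amrutam, M.~Klisse and M.~Pagliero, \emph{Inner $C^*$-selfless groups}, arXiv:2610.40198.

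\bibitem{Aus} J.~Auslander, \emph{Minimal flows and their extensions}, North-Holland Math. Stud. 153, North-Holland, 1988.

\bibitem{BKKO} E.~Breuillard, M.~Kalantar, M.~Kennedy and N.~Ozawa, \emph{$C^*$-simplicity and the unique trace property for discrete groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{126} (2017), 35--71.

\bibitem{BO} N.~P.~Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{CD} I.~Chifan and S.~Das, \emph{Rigidity results for von Neumann algebras arising from mixing extensions of profinite actions of groups on probability spaces}, Math. Ann. \textbf{378} (2020), 907--950.

\bibitem{CF} I.~Chifan and Z.~Flood, \emph{Intermediate subalgebras of cross-product von Neumann algebras arising from weakly compact actions}, arXiv:2610.33320.

\bibitem{Connes} A.~Connes, \emph{Classification of injective factors}, Ann. of Math. (2) \textbf{104} (1976), 73--115.

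\bibitem{EL} E.~G.~Effros and E.~C.~Lance, \emph{Tensor products of operator algebras}, Adv. Math. \textbf{25} (1977), 1--34.

\bibitem{Fur63} H.~Furstenberg, \emph{The structure of distal flows}, Amer. J. Math. \textbf{85} (1963), 477--515.

\bibitem{Fur98} H.~Furstenberg, \emph{Stiffness of group actions}, Lie groups and ergodic theory (Mumbai, 1996), Tata Inst. Fund. Res., 1998, 105--117.

\bibitem{Glasner} S.~Glasner, \emph{Relatively invariant measures}, Pacific J. Math. \textbf{58} (1975), 393--410.

\bibitem{Haagerup} U.~Haagerup, \emph{A new look at $C^*$-simplicity and the unique trace property of a group}, Operator algebras and applications, Abel Symp. 12, Springer, 2016.

\bibitem{HartKal} Y.~Hartman and M.~Kalantar, \emph{Stationary $C^*$-dynamical systems}, J. Eur. Math. Soc. \textbf{25} (2023), 1783--1821.

\bibitem{JS} Y.~Jiang and A.~Skalski, \emph{Maximal subgroups and von Neumann subalgebras with the Haagerup property}, Groups Geom. Dyn. \textbf{15} (2021), 849--892.

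\bibitem{Suz} Y.~Suzuki, \emph{Complete descriptions of intermediate operator algebras by intermediate extensions of dynamical systems}, Comm. Math. Phys. \textbf{375} (2020), 1273--1297.

\bibitem{Zhou} S.~Zhou, \emph{Noncommutative topological boundaries and amenable invariant random intermediate subalgebras}, arXiv:2407.10905.

\end{thebibliography}

\end{document}
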